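\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\EE}{{\mathsf E}}
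\newcommand{\HH}{{\mathsf H}}
\newcommand{\wP}{{\widehat P}}
\newcommand{\wW}{{\widetilde W}}
\newcommand{\wX}{{\widetilde X}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title[Counterexamples to Donkin's conjectures in type $A$]{Counterexamples to Donkin's tilting module and $p$-filtration conjectures in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donkin's tilting module conjecture predicts that the projective indecomposable modules for the Frobenius kernel of a simple algebraic group are restrictions of tilting modules. Bendel, Nakano, Pillen and Sobaje found counterexamples in characteristics $2$ and $3$, leaving type $A$ open. This paper shows that the conjecture fails in type $A$ in every characteristic $p>0$. The group is $SL_{2p}$ for $p$ odd and $SL_8$ for $p=2$, and the highest weight is explicit. One application is a negative answer, for the same groups, to Jantzen's question on $p$-filtrations of Weyl modules. Another gives, for every $p$, a restricted irreducible module whose tensor product with the Steinberg module has no good filtration. Thus both implications in Donkin's $p$-filtration conjecture are false.
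\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group in characteristic $p>0$, with Frobenius kernel $G_1$ and Steinberg module $\St$. Steinberg's tensor product theorem reduces the irreducible $G$-modules to those of $G_1$, and it is natural to ask for similar reductions for Weyl modules and tilting modules. In 1980, Jantzen \cite{J1} asked whether every induced module $\nabla(\lambda)$ has a \emph{good $p$-filtration}, that is, a filtration with sections $L(\sigma)\otimes\nabla(\eta)^{[1]}$, $\sigma$ restricted. In 1990, Donkin made two related conjectures. The \emph{tilting module conjecture} \cite{Don} says that, for $\mu$ restricted, the tilting module $T((p-1)\rho+\mu)$ remains indecomposable over $G_1$. The \emph{$p$-filtration conjecture} says that a module $M$ has a good $p$-filtration if and only if $\St\otimes M$ has a good filtration. The ``only if'' part amounts to the assertion that $\St\otimes L(\sigma)$ is tilting for all restricted $\sigma$. See \cite{A}, \cite{KN}, \cite{S1} for the relations among these statements.

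Much is known when $p$ is large compared to the Coxeter number $h$. Parshall and Scott \cite{PS2} answered Jantzen's question positively for $p\geq 2h-2$, assuming Lusztig's character formula. Bendel, Nakano, Pillen and Sobaje \cite{BNPS2}, \cite{BNPS4} proved the tilting module conjecture and the assertion about $\St\otimes L(\sigma)$, and answered Jantzen's question positively, for $p\geq 2h-4$. The same authors found that the tilting module conjecture fails, and that Jantzen's question has a negative answer, for $G_2$ with $p=2$ \cite{BNPS1}. In \cite{BNPS3} they gave counterexamples to the tilting module conjecture, with $p=2$ or $3$, in all types other than $A_n$ and $B_2$. Their examples depend on fundamental Weyl modules which are not irreducible, and type $A$ has no such modules. To our knowledge, no counterexample was known in type $A$, none was known for $p\geq5$, and no non-tilting module $\St\otimes L(\sigma)$, $\sigma$ restricted, was known in any type.

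This paper settles all three problems in type $A$, negatively and for every prime. Put $m=p$ if $p$ is odd and $m=4$ if $p=2$. Theorem \ref{main} gives an explicit counterexample to the tilting module conjecture for $SL_{2m}$. The conjecture then fails for every group whose Dynkin diagram contains $A_{2m-1}$. Theorem \ref{jantzen} shows that $\St\otimes\ext^mV$, where $V$ is the natural $SL_{2m}$-module, has no good $p$-filtration. Theorem \ref{steinberg} shows that, for $SL_{4m-2}$, the module $\St\otimes L((p-1)\rho-\varpi_{2m-1})$ has no good filtration.

Our use of singular weights at small $p$ has a precedent in work of Parshall and Scott \cite{PS1}. They wanted semisimple series for quantum Weyl modules at roots of unity of small order $e$. They observed that the answer is attached to a Coxeter group, and not to $e$. It can therefore be found in a convenient model and then carried to small $e$ and singular weights, in their case by the equivalences of \cite{Fie} and by translation functors. In characteristic $p$, our model consists of parity sheaves \cite{JMW} on the affine Grassmannian, and the transfer is provided by two theorems of Riche and Williamson \cite{RW1}, \cite{RW2}. We make one computation on a Schubert variety, and read the result in a singular block with $p\leq h/2$.

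The computation takes up \S5. Three intersection numbers turn out to be divisible by $p$, while a fourth is $\pm1$. As a result, the tilting module $Q=\St\otimes\ext^mV$ is not a summand of a certain indecomposable tilting module $R$, although $Q\otimes V^{[1]}$ is a summand of $R\otimes V^{[1]}$. Such a module $R$ must decompose over $G_1$. The use of intersection forms to control parity sheaves is due to \cite{JMW}, and their use to produce counterexamples in modular representation theory goes back to Williamson \cite{W}. The module-theoretic lemmas of \S3 are close in spirit to arguments in \cite{Don}, \cite{KN}, \cite{S1}. No computer calculation is used.

The main theorem is proved in \S6 and the applications in \S7, which ends with some open questions. In particular, we do not decide the Humphreys--Verma conjecture. An appendix derives the character formula we need from \cite{RW1} and \cite{RW2}.

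\section{Notation: groups and lattices}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$, and
$$m=p\ \text{ if $p$ is odd},\qquad m=4\ \text{ if $p=2$}.$$
Modules are rational and finite dimensional. Our general reference is \cite{J2}. We work with $GL_n$. All the modules considered have a central character, so the results hold equally for $SL_n$.

\medskip\noindent\underline{Group notation:}
\begin{enumerate}
\item $G=GL_n(\kk)$ with $n$ even, $V$ is the natural module, $T$ is the diagonal torus, and $W$ is the Weyl group, with longest element $w_0$. The upper and lower unitriangular groups are $U^\pm$, with Frobenius kernels $U_1^\pm$. The Frobenius twist is $M^{[1]}$, and $M^{[-1]}$ is the untwist of a module on which $G_1$ acts trivially.

\item Weights are elements of $\bZ^n=\bigoplus\bZ\epsilon_i$, and exponents denote repeated entries. Put $\rho=(n-1,\dots,1,0)$ and $\varpi_i=(1^i,0^{n-i})$. A weight $\sigma$ is restricted if $0\leq\sigma_i-\sigma_{i+1}<p$ for all $i$.

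\item $\varpi=\varpi_{n/2}$ and $\sigma_0=(p-1)\rho+w_0\varpi$. For $0\leq i\leq n/2$,
$$\theta_i=(1^i,0^{n-2i},(-1)^i),\qquad \kappa_i=(p-1)\rho+\varpi+p\theta_i.$$

\item $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$, $T(\lambda)$ are the irreducible, Weyl, induced and indecomposable tilting modules, and $\chi(\lambda)$ is the Weyl character. Put $\St=L((p-1)\rho)$. The contravariant duality is $M\mapsto M^\tau$. It fixes tilting modules.

\item $\wP(\kappa)$ is the indecomposable projective $G_1T$-module with \emph{highest} weight $\kappa$. If $\xi^0$ is restricted, then $\wP((p-1)\rho+\xi^0+p\eta)$ has head $L((p-1)\rho+w_0\xi^0)\otimes p\eta$; see \cite[II.11]{J2}.

\item For a projective $G_1T$-module $M$, write $\ch M=\ch\St\cdot q(M)$ and $q(M)=\sum_\xi q(M)_\xi e^\xi$. Thus $q(M)_\xi\geq0$ is the multiplicity in $M$ of the baby Verma module with highest weight $(p-1)\rho+\xi$. This is the Steinberg quotient of \cite{S2}.

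\item $Q=\St\otimes\ext^{n/2}V$ and $S_i=\End(\ext^iV)$. These are tilting modules.
\end{enumerate}

\medskip\noindent\underline{Lattice notation:}
\begin{enumerate}
\item $\Gr$ is the affine Grassmannian of $\bC[[t]]$-lattices in $\bC((t))^n$. For $\nu\in\bZ^n$, put $\Lambda_\nu=\bigoplus_i t^{-\nu_i}\bC[[t]]e_i$. We write $\Gamma\subset_d\Lambda$ if $\Gamma\subset\Lambda$ and $\dim\Lambda/\Gamma=d$.

\item $\Gr^{\leq i}$ is the closure of the $GL_n(\bC[[t]])$-orbit of $\Lambda_{\theta_i}$. It contains $\Lambda_\nu$ if and only if $\nu\in W\theta_l$ for some $l\leq i$. We have $\dim\Gr^{\leq1}=2n-2$.

\item $\Lambda'=\Lambda_{-\varpi}$, so that $t\Lambda_0\subset_{n/2}\Lambda'\subset_{n/2}\Lambda_0$. The parahoric subgroup $P$ is the stabilizer of $\Lambda_0$ and $\Lambda'$. Every $P$-orbit contains some $\Lambda_\nu$, and $\nu$ is unique up to permuting the first $n/2$ and the last $n/2$ entries.

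\item $\Xi=W(\varpi+p\bZ^n)$. For $\xi\in W(\varpi+p\nu)$, put $\sO_\xi=P\Lambda_\nu$. The $P$-orbits are thus indexed by the dominant weights in $\Xi$.

\item Sheaves have coefficients in $\kk$. The indecomposable self-dual parity sheaf supported on $\overline{\sO_\xi}$ is $\sE_\xi$ \cite{JMW}. A \emph{$P$-parity complex} is a finite direct sum of shifts of the $\sE_\xi$. The skyscraper sheaf at $\Lambda_0$ is $\delta=\sE_\varpi$.

\item $\sV$ and $\sV^-$ are the constant perverse sheaves on the projective spaces $\{\Gamma\,|\,\Lambda_0\subset_1\Gamma\}$ and $\{\Gamma\,|\,\Gamma\subset_1\Lambda_0\}$. Convolution is denoted $*$, and $\sS=\sV^-*\sV\cong\sV*\sV^-$. Under the geometric Satake equivalence \cite{MV}, the objects $\delta,\sV,\sV^-,\sS$ correspond to $\kk,V,V^*,V^*\otimes V$.
\end{enumerate}

\section{Modules for $G$ and $G_1T$}

For a $G$-module $M$ and a weight $\kappa$, let $r(M,\kappa)$ be the rank of the natural map $(M^{U^+})_\kappa\to(M_{U^-})_\kappa$ from invariants to coinvariants. For a $G_1T$-module, define $r_1(M,\kappa)$ in the same way using $U_1^\pm$. The first lemma holds for any reductive group with simply connected derived group.

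\begin{lem}\label{ranks}
(a) If $M$ is tilting, then $r(M,\kappa)$ is the multiplicity of $T(\kappa)$ as a summand of $M$. If $M$ is $G_1T$-projective, then $r_1(M,\kappa)$ is the multiplicity of $\wP(\kappa)$ as a summand of $M$.

(b) If $\lambda-\kappa$ is a nonzero sum of simple roots, each occurring fewer than $p$ times, then $r_1(T(\lambda),\kappa)=0$.

(c) Let $\lambda-\kappa$ be a sum of simple roots from a subset $J$. Then $r_1(T(\lambda),\kappa)$ is unchanged when the group is replaced by the derived group of the Levi subgroup $L_J$, and $\lambda,\kappa$ by their restrictions.
\end{lem}

\begin{proof}
For (a), we can assume that $M$ is indecomposable. The number $r(M,\kappa)$ is the rank of the composition pairing between $\Hom_G(\Delta(\kappa),M)$ and $\Hom_G(M,\nabla(\kappa))$. Since $M$ is tilting, a nonzero composite extends to maps $T(\kappa)\to M\to T(\kappa)$. Their composite is nonzero in weight $\kappa$, hence is an automorphism. So $M\cong T(\kappa)$, and then the rank is $1$. The second assertion is proved in the same way, using the baby Verma submodule and the dual baby Verma quotient of $\wP(\kappa)$ with highest weight $\kappa$, and the fact that $M$ is projective and injective.

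In (b), $\kappa+a\alpha$ is not a weight of $T(\lambda)$ when $\alpha$ is simple and $a\geq p$. The distribution algebras of $U^\pm$ are generated by the divided powers of the simple root vectors. So, in weight $\kappa$, the $U_1^+$-invariants are the $U^+$-invariants and the $U_1^-$-coinvariants are the $U^-$-coinvariants. Hence $r_1(T(\lambda),\kappa)=r(T(\lambda),\kappa)=0$.

For (c), the sum of the weight spaces of $T(\lambda)$ in $\lambda+\bZ J$ is the indecomposable tilting $L_J$-module of highest weight $\lambda$ \cite[II.E.12]{J2}. If $\alpha$ is a positive root and $\kappa+\alpha$ is a weight of $T(\lambda)$, then $\alpha\in\bZ J$. So only the roots of $L_J$ enter the definition of $r_1(T(\lambda),\kappa)$.
\end{proof}

\begin{lem}\label{good}
If $\St\otimes M$ has a good filtration, then so does $H^0(G_1,\St\otimes M)^{[-1]}$.
\end{lem}

\begin{proof}
Let $\eta$ be dominant. Since $\St\otimes M$ is $G_1$-injective,
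$$\Ext^1_G(\Delta(\eta),H^0(G_1,\St\otimes M)^{[-1]})\cong\Ext^1_G(\Delta(\eta)^{[1]},\St\otimes M).$$
Now $\St$ is a summand of $\St\otimes\St^*\otimes\St$. So this space is a summand of $\Ext^1_G(\St\otimes\Delta(\eta)^{[1]},\St\otimes\St\otimes M)$. The latter vanishes, because $\St\otimes\Delta(\eta)^{[1]}\cong\Delta((p-1)\rho+p\eta)$ and $\St\otimes(\St\otimes M)$ has a good filtration \cite[II.3.19, II.4.21]{J2}. The lemma follows from \cite[II.4.16]{J2}.
\end{proof}

The module $Q$ has $\wP(\kappa_0)$ as a $G_1T$-summand. Since $q(\wP(\kappa_0))$ is $W$-invariant \cite[II.11.7]{J2} and $q(Q)=\sum_{\xi\in W\varpi}e^\xi$, we have $Q\cong\wP(\kappa_0)$. In particular, the $G_1$-head of $Q$ is $L(\sigma_0)$.

For $\mu$ dominant, $M=T((p-1)\rho+\mu)$ is a summand of $\St\otimes T(\mu)$, so it is $G_1T$-projective. For such $M$ and for $\sigma$ restricted, define $G$-modules
$$\HH(M)=\Hom_{G_1}(M,Q)^{[-1]},\qquad \EE_\sigma(M)=\Hom_{G_1}(M,L(\sigma))^{[-1]}.$$
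The module $\HH(M)$ has a good filtration by Lemma \ref{good}, and $Q\twoheadrightarrow L(\sigma_0)$ induces a surjection $\HH(M)\twoheadrightarrow\EE_{\sigma_0}(M)$. For $\sigma=(p-1)\rho+w_0\xi^0$, the weight spaces are given by
\begin{align}
\dim\EE_\sigma(M)_{-\eta}&=r_1(M,(p-1)\rho+\xi^0+p\eta),\label{Eweights}\\
\dim\HH(M)_{-\eta}&=\sum_{\xi\in W\varpi}q(M)_{\xi+p\eta}.\label{Hweights}
\end{align}
The second formula is the usual count of homomorphisms $M\to Q\otimes p\eta$ by baby Verma filtrations.

\begin{lem}\label{splitting}
Let $M=T((p-1)\rho+\mu)$, and let $v\in S_j$ be a nonzero vector of weight $-\theta_j$. Suppose that $\EE_{\sigma_0}(M)_{-\theta_j}$ is nonzero and is spanned by the images of the vectors $\phi(v)$, $\phi\in\Hom_G(S_j,\HH(M))$. Then $M\cong T(\kappa_j)$.
\end{lem}

\begin{proof}
Choose $\phi_1,\dots,\phi_s$ so that the images of the $\phi_i(v)$ form a basis. By (\ref{Eweights}), $s$ is the multiplicity of $\wP(\kappa_j)\cong Q\otimes p\theta_j$ in $M$. The $\phi_i$ define a $G$-map
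$$g:M\to N:=(Q\otimes S_j^{*[1]})^{\oplus s}.$$
The $\theta_j$-weight space of $S_j^*$ gives a $G_1T$-summand $N_0\cong\wP(\kappa_j)^{\oplus s}$ of $N$, which contains the highest weight space $N_{\kappa_j}$. Let $g_0:M\to N_0$ be the corresponding component of $g$. By the choice of the $\phi_i$, it is surjective on heads. So it is a split surjection, and its kernel has no summand $\wP(\kappa_j)$.

The dual $G$-map $g^\tau:N\to M$ restricts on $N_0$ to the split injection $g_0^\tau$. By the Krull--Schmidt theorem, $g_0g_0^\tau$ is an automorphism of $N_0$. Thus $gg^\tau$ is bijective on $N_{\kappa_j}$, and $r(M,\kappa_j)\geq s>0$. Now apply Lemma \ref{ranks}(a).
\end{proof}

\section{Parity sheaves and tilting characters}

For a $P$-parity complex $\sF$ and $\xi\in\Xi$, let $q(\sF)_\xi$ be the total dimension of the stalk of $\sF$ at a point of $\sO_\xi$. Put $q(\sF)=\sum_{\xi\in\Xi}q(\sF)_\xi e^\xi$. The following formula is a consequence of \cite{RW1} and \cite{RW2}. The derivation is given in the appendix.

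\begin{prop}\label{dictionary}
For dominant $\xi\in\Xi$, we have $q(T((p-1)\rho+\xi))=q(\sE_\xi)$.
\end{prop}

Recall from \cite[\S4.1]{JMW} that the direct image of the constant sheaf on a generalized Bott--Samelson variety is a parity complex, with stalks in even degrees. Every $\sE_\xi$ is, up to shift, a summand of such a direct image, and so is $\sE_\xi*\sV$. In particular, $\sE_\xi*\sV$ is a $P$-parity complex.

\begin{lem}\label{convolution}
Let $\xi\in\Xi$ be dominant. If $\sV[1]$ is a summand of $\sE_\xi*\sV$, then $(Q\otimes V^{[1]})^{\oplus2}$ is a summand of $T((p-1)\rho+\xi)\otimes V^{[1]}$.
\end{lem}

\begin{proof}
The stalk of $\sE_\xi*\sV$ at $\Lambda_\nu$ is, up to shift, the cohomology of $\sE_\xi$ on the projective space $\{\Lambda\,|\,\Lambda\subset_1\Lambda_\nu\}$. Its Euler characteristic is the sum of those of the stalks at the torus fixed points $\Lambda_{\nu-\epsilon_i}$. The stalks of each of the two complexes lie in degrees of a single parity. Hence
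$$q(\sE_\xi*\sV)=q(\sE_\xi)\cdot\ch V^{[1]}.$$
The module $\St\otimes V^{[1]}$ is tilting, and therefore so are $T((p-1)\rho+\xi)\otimes V^{[1]}$ and $Q\otimes V^{[1]}$. Tilting modules are determined by their characters. So, by Proposition \ref{dictionary}, $T((p-1)\rho+\xi)\otimes V^{[1]}$ has one summand $T((p-1)\rho+\xi')$ for each summand $\sE_{\xi'}[d]$ of $\sE_\xi*\sV$. The case $\xi=\varpi$ shows that $\sV$ corresponds to $Q\otimes V^{[1]}$. Finally, $\sE_\xi*\sV$ is self-dual, so it has $\sV[-1]$ as a summand along with $\sV[1]$.
\end{proof}

\section{A Schubert variety}

In this section and the next, $n=2m$. Put
\begin{equation}\label{mu}
\mu=(p+1,\;p,\;1^{m-2},\;0^{m-2},\;1-p,\;-p).
\end{equation}
This weight is restricted. It lies in $W(\varpi+p\nu^*)$, where $\nu^*=(1,0^{m-2},-1,1,0^{m-2},-1)$.

Let $\wX$ be the variety of quadruples of lattices $(\Gamma_1,\Gamma_2,\Gamma_3,\Lambda)$ satisfying
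\begin{equation}\label{tower}
\begin{gathered}
t\Lambda_0\subset\Gamma_1\subset_1\Lambda',\qquad \Gamma_1\subset\Gamma_2\subset_2\Lambda_0,\\
\Gamma_2\subset_1\Gamma_3\subset t^{-1}\Gamma_1,\qquad \Gamma_3\subset_1\Lambda\subset t^{-1}\Gamma_2.
\end{gathered}
\end{equation}
It is a tower of Grassmann bundles of relative dimensions $m-1$, $2m-2$, $m$, $2m-2$. So it is smooth and projective of dimension $6m-5$. The pairs $(\Lambda_0,\Lambda')$, $(\Lambda_0,\Gamma_1)$, $(\Gamma_1,\Gamma_2)$, $(\Gamma_2,\Gamma_3)$ generate periodic flags, and each step in (\ref{tower}) inserts one lattice into the preceding flag. Thus $\wX$ is a generalized Bott--Samelson variety. Let $\pi:\wX\to\Gr$ be the $P$-equivariant projection to $\Lambda$, and let $X$ be its image. Then
$$\sM=\pi_*\kk_{\wX}[6m-5]$$
is a self-dual $P$-parity complex. Define closed subsets
$$X'=\{\Lambda\in X\,|\,\Lambda\supset\Lambda'\},\qquad X''=\{\Lambda\in X\,|\,\Lambda\subset t^{-1}\Lambda'\}.$$

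\begin{lem}\label{orbits}
(a) $X\subset\Gr^{\leq2}$, and $X\setminus(X'\cup X'')=\sO_\mu\cup\sO_{\varpi+p\theta_1}$. The orbit $\sO_\mu$ is dense in $X$, and $\pi$ is bijective over it.

(b) No summand of $\sM$ has support $\Gr^{\leq1}$.
\end{lem}

\begin{proof}
Suppose that $\Lambda=\Lambda_\nu\in X$. By (\ref{tower}), $t\Lambda_0\subset\Lambda\subset t^{-1}\Lambda_0$, and $\Gamma_2$ has colength $2$ in both $\Lambda$ and $\Lambda_0$. So $\nu\in W\theta_l$ with $l\leq2$. Since $\Gamma_1\subset\Lambda$, at most one of the last $m$ entries of $\nu$ is $-1$, and there is none exactly when $\Lambda\in X'$. Since $\Gamma_3\subset t^{-1}\Lambda'$, at most one of the first $m$ entries is $1$, and there is none exactly when $\Lambda\in X''$. Outside $X'\cup X''$, this leaves only the orbits of $\Lambda_{\nu^*}$ and $\Lambda_{\theta_1}$.

Over either of these two points, we must have $\Gamma_1=\Lambda\cap\Lambda'$ and $\Gamma_3=\Lambda\cap t^{-1}\Lambda'$. Over $\Lambda_{\nu^*}$, we must also have $\Gamma_2=\Lambda\cap\Lambda_0$, and these three lattices do satisfy (\ref{tower}). All the other orbits lie in the closed set $X'\cup X''\cup\Gr^{\leq1}$, which does not contain $\Lambda_{\nu^*}$. Since $X$ is irreducible, (a) follows.

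Over $\Lambda_{\theta_1}$, we have $\Gamma_3=\Lambda\cap\Lambda_0$, and $\Gamma_2$ can be any lattice with $\Gamma_1+t\Lambda\subset\Gamma_2\subset_1\Gamma_3$. So the fiber is $\bP^{m-2}$, and the stalk of $\sM$ there lies in degrees $\leq 2(m-2)-(6m-5)=1-4m$. An indecomposable summand with support $\Gr^{\leq1}$, or else its Verdier dual, would have a nonzero stalk at $\Lambda_{\theta_1}$ in some degree $\geq-\dim\Gr^{\leq1}=2-4m$. This proves (b).
\end{proof}

Let $Z=\pi^{-1}(\Lambda_0)$, and let $Y\subset\wX$ be defined by $\Gamma_3\subset\Lambda_0$, so that $Z\subset Y$. Identify $\Lambda_0/t\Lambda_0$ with $\bC^n$, and put $A=\Lambda'/t\Lambda_0$ and $K_i=\Gamma_i/t\Lambda_0$. Then $Z$ is the variety of flags
$$K_1\subset K_2\subset K_3\subset\bC^n,\qquad K_1\subset A,$$
of dimensions $m-1$, $n-2$, $n-1$. It is smooth of dimension $3m-2$, and $Y$ is a $\bP^{n-2}$-bundle over it. The last two steps of (\ref{tower}) show that the normal bundles, restricted to $Z$, are
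\begin{equation}\label{normal}
N_{Y/\wX}=\Hom(K_3/K_2,K_1),\qquad N_{Z/Y}=\Hom(\bC^n/K_3,K_2).
\end{equation}

\begin{lem}\label{euler}
No shift of $\delta$ is a summand of $\sM$.
\end{lem}

\begin{proof}
The natural map from the costalk of $\sM$ at $\Lambda_0$ to its stalk is multiplication on $H^*(Z,\kk)$ by the Euler class of $N_{Z/\wX}$. This map is nonzero if a shift of $\delta$ is a summand. So it suffices to show that the Euler class $e$ of the dual bundle vanishes modulo $p$.

The variety $Z$ is a tower of three projective bundles, obtained by choosing $K_1$, then $K_3$, then $K_2$. So $H^2(Z,\bZ)$ has basis
$$x=c_1(A/K_1),\qquad y=c_1(\bC^n/K_3),\qquad z=c_1(K_3/K_2).$$
We have $c(K_1^*)=(1-x)^{-1}$ and $c(K_2^*)=(1-y)^{-1}(1-z)^{-1}$. By (\ref{normal}),
$$e=\Big(\sum_{i=0}^{2m-2}(2m-1-i)\,y^{2m-2-i}z^i\Big)\Big(\sum_{j=0}^{m-1}x^{m-1-j}z^j\Big).$$
Integration over the choice of $K_2$ sends $z^{m-1}$ to $1$, and $z^{m-1+j}$ to $x^j-yx^{j-1}$ for $j\geq1$. Integration over the choice of $K_3$ sends $y^{m+j}$ to $x^j$ for $j\geq0$. Lower powers go to $0$. Consequently, for $a+b+c=3m-2$,
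$$\int_Zx^ay^bz^c=\begin{cases}1,&\text{if $c=m-1$ and $b\geq m$};\\ -1,&\text{if $b=m-1$ and $c\geq m$};\\ 0,&\text{otherwise.}\end{cases}$$
Collecting the positive and the negative terms gives
\begin{align*}
\int_Z ex&=\sum_{i=0}^{m-2}(2m-1-i)-m(m-1)=\frac{m(m-1)}2,\\
\int_Z ey&=\sum_{i=0}^{m-1}(2m-1-i)-(m-1)m=\frac{m(m+1)}2,\\
\int_Z ez&=\sum_{i=0}^{m-2}(2m-1-i)-m^2=\frac{m(m-3)}2.
\end{align*}
By the choice of $m$, all three numbers are divisible by $p$. Since $e$ has complex degree $\dim Z-1$, Poincar\'e duality shows that $e=0$ in $H^*(Z,\kk)$.
\end{proof}

Write $\sS=\varrho_*\kk_{\widetilde S}[2n-2]$, where
$$\widetilde S=\{(\Gamma,\Lambda)\,|\,\Gamma\subset_1\Lambda_0,\ \Gamma\subset_1\Lambda\},\qquad\varrho(\Gamma,\Lambda)=\Lambda.$$
Let $F=\varrho^{-1}(\Lambda_0)\cong\bP^{n-1}$. Then $\Hom(\delta,\sS)=H_{2n-2}(F,\kk)$ is spanned by the fundamental class $[F]$.

\begin{lem}\label{composite}
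There are morphisms $\delta[1]\to\sM\to\sS[1]$ whose composite is nonzero.
\end{lem}

\begin{proof}
The subvariety $Z$ has codimension $3m-3$ in $\wX$, so its fundamental class defines a morphism $\delta[1]\to\sM$. The map $\psi:Y\to\widetilde S$, $(\Gamma_1,\Gamma_2,\Gamma_3,\Lambda)\mapsto(\Gamma_3,\Lambda)$, is a proper map of smooth varieties over $\Gr$, and $\dim Y-\dim\widetilde S=m-2$. Restriction to $Y$, followed by the Gysin map of $\psi$, therefore defines a morphism $\sM\to\sS[1]$.

The composite is the class $\psi_*(e(N_{Y/\wX})\cap[Z])\in H_{2n-2}(F,\kk)$. The map $\psi:Z\to F$ records $K_3$. If $K_3\not\supset A$, then $K_1=K_3\cap A$, and the fiber is the $\bP^{m-1}$ of hyperplanes $K_2/K_1$ in $K_3/K_1$. On this fiber, $N_{Y/\wX}\cong\sO(-1)^{\oplus(m-1)}$ by (\ref{normal}). So the composite is $\pm[F]$.
\end{proof}

\begin{prop}\label{geometry}
$\sV[1]$ is a summand of $\sE_\mu*\sV$.
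\end{prop}

\begin{proof}
By Lemma \ref{composite}, some indecomposable summand $\sF$ of $\sM$ admits morphisms $g:\delta[1]\to\sF$ and $f:\sF\to\sS[1]$ with $fg\neq0$. We first show that $\sF\cong\sE_\mu$.

Suppose that $\sF$ is supported on $X'$, and let $i:X'\to\Gr$ be the inclusion. Then $f$ factors through $i_*i^!\sS[1]$. By base change, $i^!\sS=\varrho_*\omega_D[2-2n]$, where $\omega_D$ is the dualizing complex of $D=\varrho^{-1}(X')$. Let $D^\circ$ be the open subset of $D$ on which $\Gamma\not\supset\Lambda'$. On $D^\circ$, we have $\Lambda=\Gamma+\Lambda'=\Lambda_0$, so $D^\circ$ is a dense open subset of $F$. Restriction to $D^\circ$, and then to one of its points, gives a morphism $i_*i^!\sS\to\delta$ which sends $[F]$ to the identity of $\delta$. Hence $g$ is a split injection, contrary to Lemma \ref{euler}.

If $\sF$ is supported on $X''$, argue in the same way with $\sS\cong\sV*\sV^-$. This complex is the direct image from the variety of pairs $(\Gamma,\Lambda)$ with $\Lambda_0\subset_1\Gamma$ and $\Lambda\subset_1\Gamma$. Over $X''$, the open condition $\Gamma\not\subset t^{-1}\Lambda'$ forces $\Lambda=\Gamma\cap t^{-1}\Lambda'=\Lambda_0$, and we reach the same contradiction.

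The support of $\sF$ is an orbit closure, and the closure of $\sO_{\varpi+p\theta_1}$ is $\Gr^{\leq1}$. So Lemma \ref{orbits} shows that $\sF$ has support $X$, and that $\sF\cong\sE_\mu$.

Under the Satake equivalence, $fg$ is a nonzero multiple of the coevaluation $\kk\to V\otimes V^*$. The induced map $V\to V\otimes V^*\otimes V$ is a split injection, with retraction given by contracting the last two factors. So $(fg)*\mathrm{id}_{\sV}$ is a split injection, and hence so is $g*\mathrm{id}_\sV:\sV[1]\to\sE_\mu*\sV$.
\end{proof}

\section{Tilting modules}

Continue with $n=2m$, and put $R=T((p-1)\rho+\mu)$, with $\mu$ as in (\ref{mu}).

\begin{lem}\label{multiplicityspaces}
For every restricted $\sigma$, the module $\EE_\sigma(R)$ has a good filtration. Also, $G$ acts trivially on $\EE_{\sigma_0}(R)$.
\end{lem}

\begin{proof}
Write $\sigma=(p-1)\rho+w_0\xi^0$, and let $-\eta$ be a weight of $\EE_\sigma(R)$ with $\eta$ dominant. We claim that $\eta_1-\eta_n\leq1$. Put $\xi=\xi^0+p\eta$. By (\ref{Eweights}), $\wP((p-1)\rho+\xi)$ is a summand of $R$, so $q(R)_\xi\neq0$. By Proposition \ref{dictionary}, $\xi\in\Xi$ and $\sO_\xi\subset X$. In particular, the entries of $\xi$ lie between $-p$ and $p+1$, and those of $\xi^0$ are not all equal.

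Suppose that $\eta_1-\eta_n\geq2$. Then $\xi_1-\xi_n\geq2p+1$, so $\xi_1=p+1$ and $\xi_n=-p$. Thus $\sO_\xi$ lies in neither $X'$ nor $X''$. Since $\xi$ is not restricted, Lemma \ref{orbits}(a) gives $\xi=\varpi+p\theta_1$. But
$$\mu-(\varpi+p\theta_1)=(p-1)(\epsilon_2-\epsilon_{n-1}),$$
so $r_1(R,\kappa_1)=0$ by Lemma \ref{ranks}(b). This contradiction proves the claim.

All the dominant weights of $\EE_\sigma(R)$ are therefore minimal, so it is a direct sum of irreducible induced modules. For $\sigma=\sigma_0$, the action of the center shows that $\sum\eta_i=0$, and hence $\eta=0$.
\end{proof}

\begin{thm}\label{main}
Let $n=2m$. As a $G_1T$-module, $R=T((p-1)\rho+\mu)$ has $Q\oplus Q$ as a direct summand. In particular, the tilting module conjecture is false for $SL_{2p}$ in characteristic $p>2$, and for $SL_8$ in characteristic $2$.
\end{thm}

\begin{proof}
By Proposition \ref{geometry} and Lemma \ref{convolution}, $(Q\otimes V^{[1]})^{\oplus2}$ is a summand of $R\otimes V^{[1]}$. On restriction to $G_1$, we find that $Q^{\oplus2n}$ is a summand of $R^{\oplus n}$. So $\dim\EE_{\sigma_0}(R)\geq2$. By Lemma \ref{multiplicityspaces} and (\ref{Eweights}), $r_1(R,\kappa_0)\geq2$, as required. The last assertion follows because $\mu$ is restricted.
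\end{proof}

\begin{cor}
The tilting module conjecture is false in characteristic $p$ for every simple, simply connected group whose Dynkin diagram has a subdiagram of type $A_{2m-1}$. This includes $SL_N$ for all $N\geq2m$, and all classical types of rank at least $2m$.
\end{cor}

\begin{proof}
Extend $\mu$ from the subdiagram to a restricted weight $\widetilde\mu$, and put $\lambda=(p-1)\rho+\widetilde\mu$. By Theorem \ref{main} and Lemma \ref{ranks}(c), $r_1(T(\lambda),\kappa)\geq2$ for some $\kappa$. So $T(\lambda)$ decomposes over $G_1T$.
\end{proof}

\begin{rem}
The smallest example is $SL_6$ with $p=3$. In terms of fundamental weights, $R=T(3,4,3,4,3)$. The conjecture predicts the $G_1$-socle $L(1,0,1,0,1)$, but the socle also contains $L(2,2,1,2,2)$ at least twice. For $SL_8$ with $p=2$, the module is $T(2,2,1,2,1,2,2)$.
\end{rem}

\section{Applications}

We now treat the two implications in the $p$-filtration conjecture, and then list some open questions.

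\subsection{Good $p$-filtrations}

\begin{thm}\label{jantzen}
Let $n=2m$. The tilting module $Q=\St\otimes\ext^mV$ has no good $p$-filtration. Consequently, at least one of the induced modules $\nabla((p-1)\rho+\xi)$, $\xi\in W\varpi$, has no good $p$-filtration.
\end{thm}

\begin{proof}
Let $\sigma$ be restricted and $\eta$ dominant. Since $R$ is $G_1$-projective, Lemma \ref{multiplicityspaces} gives
$$\Ext^1_G(R,L(\sigma)\otimes\nabla(\eta)^{[1]})\cong H^1(G,\EE_\sigma(R)\otimes\nabla(\eta))=0.$$
Suppose that $Q$ has a good $p$-filtration. The top section is a $G_1$-semisimple quotient of $Q$, so it is $L(\sigma_0)$. The kernel of $Q\to L(\sigma_0)$ then has a good $p$-filtration, and every $G$-map $R\to L(\sigma_0)$ lifts to $Q$. In other words, $\HH(R)^G$ maps onto $\EE_{\sigma_0}(R)^G$. The latter is all of $\EE_{\sigma_0}(R)$, and is nonzero by Theorem \ref{main}. Lemma \ref{splitting}, with $j=0$, gives $R\cong T(\kappa_0)$, which is false.

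The last assertion holds because $Q$ has a filtration whose sections are the indicated induced modules.
\end{proof}

Thus Jantzen's question has a negative answer in type $A$. Since $\St\otimes Q$ is tilting, the ``if'' part of the $p$-filtration conjecture fails as well.

\subsection{Tensoring with the Steinberg module}

Now take
$$n=4m-2,\qquad j=m-1.$$
We transplant the example of \S6 to a Levi subgroup of $GL_n$. It is placed so that the trivial module $\EE_{\sigma_0}(R)$ becomes the highest weight space of a module with highest weight $\theta_j$. We first record a property of $\nabla(\theta_j)$.

\begin{lem}\label{trace}
There is a nonzero $G$-map $\varepsilon:\nabla(\theta_j)\to\kk$ which vanishes on the image of every $G$-map $S_i\to\nabla(\theta_j)$ with $i\leq j+2$ and $i\neq j$. Moreover, $\dim\Hom_G(S_j,\nabla(\theta_j))=1$.
\end{lem}

\begin{proof}
The module $S_i$ has a basis of matrix units $E_{I,I'}$, indexed by pairs of $i$-element subsets of $\{1,\dots,n\}$. Exterior multiplication and comultiplication give $G$-maps $u_i:S_i\to S_j$ for $i<j$, and $d_i:S_i\to S_j$ for $i>j$, with
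$$u_i(E_{I,I'})=\sum_{D\cap(I\cup I')=\emptyset}\pm E_{I\cup D,I'\cup D},\qquad d_i(E_{I,I'})=\sum_{D\subset I\cap I'}\pm E_{I\setminus D,I'\setminus D}.$$
Here $|D|=|i-j|$, and all signs are $+$ when $I=I'$. Hence
$$\tr\circ\, u_i=\binom{n-i}{j-i}\tr,\qquad \tr\circ\, d_i=\binom ij\tr.$$
The presentation of Schur modules in \cite[II.2]{ABW}, applied to $\ext^{n-j}V\otimes\ext^jV\cong S_j\otimes\det$, says that $\nabla(\theta_j)=S_j/\sum_{i<j}u_i(S_i)$. For $i<j$, we have $n-i=3m+(m-2-i)$ with $0\leq m-2-i<j-i<m$. Since $m$ is a power of $p$, Lucas' theorem shows that $p$ divides $\binom{n-i}{j-i}$. So the trace on $S_j$ factors through a nonzero map $\varepsilon:\nabla(\theta_j)\to\kk$.

By Pieri's rule, $\ch S_i=\sum_{l\leq i}\chi(\theta_l)$ for $i\leq n/2$. So $\Hom_G(S_i,\nabla(\theta_j))$ is zero for $i<j$, and is one-dimensional for $j\leq i\leq j+2$. For $i>j$, it is spanned by the map induced by $d_i$, because $d_i$ is nonzero in weight $\theta_j$. Finally, $\binom{j+1}j=m$ and $\binom{j+2}j=m(m+1)/2$ are divisible by $p$.
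\end{proof}

\begin{thm}\label{steinberg}
Let $n=4m-2$. Then $\St\otimes L(\sigma_0)$ has no good filtration. Thus, for $SL_{4m-2}$ and the restricted weight $\sigma=(p-1)\rho-\varpi_{2m-1}$, the module $\St\otimes L(\sigma)$ is not tilting.
\end{thm}

\begin{proof}
With the $2m$-tuple $\mu$ of (\ref{mu}), put
$$\mu'=((p+1)^j,\;\mu,\;(-p)^j)\in\Xi,\qquad R'=T((p-1)\rho+\mu').$$
Write $\HH=\HH(R')$ and $\EE=\EE_{\sigma_0}(R')$.

We first determine the weights. The orbit $\sO_{\mu'}$ lies in $\Gr^{\leq j+2}$. By Proposition \ref{dictionary} and (\ref{Hweights}), every dominant weight of $\HH$, and hence of $\EE$, is some $\theta_i$ with $i\leq j+2$. Also, $-\theta_i\in W\theta_i$, so $\dim\EE_{\theta_i}=r_1(R',\kappa_i)$ by (\ref{Eweights}). This number is zero for $i=j+2$, since $\varpi+p\theta_{j+2}\not\leq\mu'$. It is zero for $i=j+1$ by Lemma \ref{ranks}(b), since
$$\mu'-(\varpi+p\theta_{j+1})=(p-1)(\epsilon_{j+2}-\epsilon_{n-j-1}).$$
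It is at least $2$ for $i=j$, by Theorem \ref{main} and Lemma \ref{ranks}(c), applied to the subgroup $SL_{2m}$ on the middle $2m$ coordinates. So $\theta_j$ is the highest weight of $\EE$.

Suppose that $\St\otimes L(\sigma_0)$ has a good filtration. The dual of $R'$ is a summand of $\St^*\otimes T(\mu')^*$, and $\St^*$ is the tensor product of $\St$ with a power of $\det$. So Lemma \ref{good} shows that $\EE$ has a good filtration. Hence there is a surjection $\EE\to\nabla(\theta_j)^{\oplus s}$, $s>0$, which is bijective in weights $\pm\theta_j$.

Since $R'\not\cong T(\kappa_j)$, Lemma \ref{splitting} shows that the images of the vectors $\phi(v)$, $\phi\in\Hom_G(S_j,\HH)$, span a proper subspace of $\EE_{-\theta_j}$. Composing with a suitable projection $\nabla(\theta_j)^{\oplus s}\to\nabla(\theta_j)$, we obtain a surjection
$$\beta:\HH\to\nabla(\theta_j)$$
such that $\beta\phi(v)=0$ for all $\phi$. The space $\Hom_G(S_j,\nabla(\theta_j))$ is spanned by the quotient map, which does not kill $v$. So $\beta\phi=0$ for all $\phi\in\Hom_G(S_j,\HH)$.

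On the other hand, $\HH$ has a good filtration with sections $\nabla(\theta_i)$, $i\leq j+2$. Each such section is a quotient of the tilting module $S_i$, and the quotient map lifts to $\HH$. So $\HH$ is the sum of the images of the $G$-maps $S_i\to\HH$, $i\leq j+2$. By the previous paragraph and Lemma \ref{trace}, $\varepsilon\beta$ vanishes on all these images. Thus $\varepsilon\beta=0$, although $\beta$ is surjective and $\varepsilon\neq0$. This contradiction proves the theorem.
\end{proof}

A restricted irreducible module trivially has a good $p$-filtration. So the ``only if'' part of the $p$-filtration conjecture is also false. The smallest instance of Theorem \ref{steinberg} is $L(2,2,2,2,1,2,2,2,2)$ for $SL_{10}$ with $p=3$.

\subsection{Open questions}

\begin{ques}
The Humphreys--Verma conjecture asks only that each projective indecomposable $G_1$-module extend to some $G$-module; see \cite{DG} for recent work in rank $2$. Theorem \ref{main} does not contradict it. Does $\wP((p-1)\rho+\mu')$, with $\mu'$ as in the proof of Theorem \ref{steinberg}, extend to $G$?
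\end{ques}

\begin{ques}
All the examples here have $p\leq h/2$. Does the tilting module conjecture hold for $h\leq p<2h-4$? For a given $p$, what is the smallest $n$ for which it fails for $SL_n$?
\end{ques}

\section{Appendix: The character formula}

We prove Proposition \ref{dictionary}. Let the extended affine Weyl group $\wW=W\ltimes\bZ^n$ act on ${\mathbb R}^n$, with $t_\nu$ acting as translation by $p\nu$. The length $\ell(x)$ is the number of hyperplanes $\xi_a-\xi_b\in p\bZ$ separating $xC$ from the alcove
$$C=\{\xi\,|\,\xi_1>\dots>\xi_n>\xi_1-p\}.$$
The weight $\varpi$ lies in $\overline C$, and its stabilizer $W_\varpi$ is the Young subgroup of type $(n/2,n/2)$. Let $\wW^+$ be the set of $x$ for which $xC$ is dominant.

Let $h_{x,y}$ be the value at $1$ of the $p$-Kazhdan--Lusztig polynomial. This is the total dimension of the stalk at $x$ of the parity sheaf indexed by $y$ on the affine flag variety, and $h_{x,y}=h_{x^{-1},y^{-1}}$. In the antispherical module $\mathrm{sgn}\otimes_{\bZ W}\bZ\wW$, define, for $w\in\wW^+$,
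$$N_w=\sum_{x\in\wW}h_{x,w}\otimes x=\sum_{y\in\wW^+}n_{y,w}\otimes y.$$
We use the following two results of Riche and Williamson, specialized at $1$. The first holds for all $p$. The second holds for all good $p$, which is no restriction in type $A$.

\begin{enumerate}
\item[(I)] \cite[Thm.~8.9]{RW2} If $w\in\wW^+$ is the longest element of $wW_\varpi$, then
$$\ch T(w\varpi-\rho)=\sum_y n_{y,w}\,\chi(y\varpi-\rho),$$
where $y$ runs over those elements of $\wW^+$ which are longest in $yW_\varpi$.

\item[(II)] \cite[Thm.~1.1]{RW1} The map from the spherical to the antispherical module which sends the generator to $N_{t_\rho}=\sum_{u\in W}1\otimes t_\rho u$ carries the $p$-canonical basis element indexed by $w\in\wW^+$ to $N_{t_\rho w}$. That is,
$$N_{t_\rho w}=\sum_{x\in\wW}h_{x,w_0w}\otimes t_\rho x.$$
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{dictionary}]
Choose $w$ so that $w\varpi=\xi$ and $wC$ contains $\xi+c\rho$ for small $c>0$. Then $w$ and $t_\rho w$ lie in $\wW^+$. Every hyperplane through $p\rho+\xi$ separates $t_\rho wC$ from $C$, so $t_\rho w$ is longest in $t_\rho wW_\varpi$. Similarly, $w_0wC$ is antidominant and is separated from $C$ by every hyperplane through $w_0\xi$. So $w_0w$ is the longest element of the double coset $WwW_\varpi$. In particular, $h_{x,w_0w}$ depends only on $WxW_\varpi$.

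Apply to both sides of (II) the well defined linear map $1\otimes x\mapsto\chi(x\varpi-\rho)$. The element $N_{t_\rho w}$ is invariant under right multiplication by $W_\varpi$. If $y\in\wW^+$ and $\chi(y\varpi-\rho)\neq0$, then $yW_\varpi\subset\wW^+$. So, by (I), the left side becomes $|W_\varpi|\ch T((p-1)\rho+\xi)$. By Brauer's formula, the right side becomes
$$\sum_{x\in\wW}h_{x,w_0w}\,\chi((p-1)\rho+x\varpi)=\ch\St\cdot\sum_{x\in\wW}h_{x,w_0w}\,e^{x\varpi}.$$
Therefore, $q(T((p-1)\rho+\xi))$ is supported on $\Xi$, and its coefficient at $\varpi+p\nu=t_\nu\varpi$ is $h_{t_\nu,w_0w}=h_{t_{-\nu},(w_0w)^{-1}}$.

The length function above corresponds to the Iwahori subgroup which is lower triangular modulo $t$, and then $P$ is the parahoric subgroup attached to $W_\varpi$. Since $(w_0w)^{-1}$ is longest in its $(W_\varpi,W)$-double coset, its parity sheaf is, up to shift, the pullback of $\sE_\xi$ from $\Gr$. The point $t_{-\nu}$ lies over $\Lambda_\nu$. So the coefficient in question is $q(\sE_\xi)_{\varpi+p\nu}$. Both sides are $W$-invariant, and the proposition follows.
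\end{proof}

\end{document}
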